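\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Orbit-breaking and orbit equivalence]{Orbit-breaking and orbit equivalence of purely infinite Cantor systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use orbit-breaking for local homeomorphisms to classify Cantor minimal systems without invariant measures up to topological orbit equivalence. We show that there is exactly one purely infinite ample equivalence relation which embeds continuously into $E_0$. It follows that all non-invertible surjective local homeomorphisms of the Cantor set whose orbits are dense are orbit equivalent. This extends the theorem of Giordano, Putnam and Skau from homeomorphisms to surjective local homeomorphisms. The same orbit equivalence class contains every free minimal Cantor action with finite dynamic asymptotic dimension and no invariant measure, the boundary actions of the finitely generated non-abelian free groups, and all finite products of these systems.
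\end{abstract}

\maketitle

\section*{Introduction}

Two equivalence relations on the Cantor set are \emph{orbit equivalent} if some homeomorphism carries the classes of the first onto the classes of the second. The classification of minimal systems up to this notion is the topological counterpart of Dye's theorem in ergodic theory. Giordano, Putnam and Skau proved that two minimal homeomorphisms of the Cantor set are orbit equivalent exactly when a homeomorphism matches their sets of invariant probability measures \cite[Theorem 2.2]{GPS}. With Matui, they extended this to minimal $\Z^d$-actions \cite{GMPS}. Recently, Elliott, Li and Niu have treated classes of homeomorphisms with finitely many minimal sets \cite{ELN}.

The theorems for minimal systems rest on orbit-breaking, which goes back to Putnam \cite{Put}. One breaks the orbits that pass through a small closed set, obtains an AF relation, and shows that the orbit equivalence class has not changed. However, an AF relation on a compact space always has an invariant probability measure. The method therefore does not reach the systems that have none, such as non-invertible maps and amenable actions of non-amenable groups. If invariant measures remained a complete invariant, these systems would all be orbit equivalent to one another. The purpose of this paper is to prove that this is so for local homeomorphisms and for free actions of finite dynamic asymptotic dimension.

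The neighbouring classifications point in opposite directions. Dougherty, Jackson and Kechris showed that, up to Borel isomorphism, there is only one non-smooth aperiodic hyperfinite relation with no invariant probability measure \cite{DJK}. Sullivan, Weiss and Wright showed that all minimal Cantor actions of countable groups become orbit equivalent once meagre sets are discarded \cite{SWW}. Neither theorem gives a homeomorphism of the whole space. On the other hand, if the orbit cocycles are required to be continuous, then one-sided shifts of finite type already fall into infinitely many classes, by work of Matsumoto and Matui \cite{Mat,MM}. We know of no earlier classification, in the sense of \cite{GPS}, of minimal systems without invariant measures, apart from the full shifts, which can be matched by an elementary recoding.

Our main result, Theorem~\ref{thm:main}, characterizes the orbit relation of the one-sided full two-shift by two properties. The first is pure infiniteness: the whole space can be moved into any non-empty open set without leaving the orbits. The second is a continuous form of hyperfiniteness: the relation embeds continuously into the relation $E_0$ of eventual equality of binary sequences. We verify both for non-invertible surjective local homeomorphisms with minimal orbit relation (Theorem~\ref{thm:local}), with no assumption of expansiveness. We also verify them for free minimal actions with finite dynamic asymptotic dimension and no invariant measure (Theorem~\ref{thm:actions}).

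The idea comes from Deeley, Putnam and Strung \cite{DPS}, who extended orbit-breaking to local homeomorphisms. They embed a prescribed compact space into a standard purely infinite system and break the orbits along it. The result is still purely infinite, and its $K$-theory is that of the embedded space. We use the same procedure to transplant an equivalence relation in place of $K$-theory. Given two systems, we embed closed pieces of each into the other and break the orbits along them. After infinitely many steps, both systems have been broken along the same sequence of spaces, and what remains unbroken is standard.

The main difficulty is that a general purely infinite relation comes with no local homeomorphism. We construct one, a shift on countably many letters, which generates the relation off a meagre set. We then recode it so that the meagre set is described by forbidden words. Several tools are borrowed. The first construction adapts the genericity argument of \cite{SWW}. Moving a piece along a convergent sequence of copies is a familiar device from the absorption theorems for AF relations \cite{GPS2}. Our embeddings into $E_0$ follow the marker methods of Boykin and Jackson \cite{BJ}, Gao and Jackson \cite{GJ}, and Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST}.

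Section~\ref{sec:prelim} fixes terminology, and Section~\ref{sec:E0} gives the embeddings into $E_0$. In Section~\ref{sec:OB} we introduce orbit-breaking sequences and show that the sets along which one breaks determine the relation. The shift is constructed in Section~\ref{sec:shift}. We prove the main theorem in Section~\ref{sec:main} and apply it in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a Cantor set with a fixed metric.

\subsection{Ample equivalence relations}

An equivalence relation $R$ on $X$ is \emph{ample} if it is the union of the graphs of countably many homeomorphisms between clopen subsets of $X$. The orbit relation of any second countable \'etale groupoid over $X$ is ample. We write $x\sim y$ for $(x,y)\in R$, and call $R$ \emph{minimal} if every class is dense. A map $f$ between subsets of $X$ is \emph{inner} if $f(x)\sim x$ for all $x$ in its domain. We do not ask that an inner map come from a bisection of any groupoid.

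Closed subsets always carry the restricted relation. An \emph{embedding} is a continuous injection $f$ such that $x\sim y$ if and only if $f(x)\sim f(y)$. Two sequences in $\{0,1\}^\N$ are $E_0$-equivalent if they differ in finitely many coordinates.

\begin{example}\label{ex:DR}
Let $\varphi:X\to X$ be a local homeomorphism. The orbit relation $R_\varphi$ of its Deaconu--Renault groupoid consists of the pairs $(x,y)$ with $\varphi^k(x)=\varphi^l(y)$ for some $k,l\ge0$. For a closed set $Y\subseteq X$, let $R_{\varphi,Y}$ be the relation generated by the pairs $(x,\varphi(x))$ with $x\notin Y$. Both relations are ample. When $Y$ meets each orbit at most once and contains no eventually periodic point, $R_{\varphi,Y}$ is the orbit relation of the orbit-breaking groupoid of \cite{DPS}. We reserve $\sigma$ for the one-sided shift on $\{0,1\}^\N$.
\end{example}

\subsection{Null families}

A family of sets is \emph{null} if, for each $\eta>0$, only finitely many members have diameter greater than $\eta$. A \emph{null partition} is a partition into a null family of non-empty clopen sets. Every open subset of $X$ has one. A sequence of sets \emph{converges} to a point if it is eventually contained in each neighbourhood of that point. The next lemma is essentially due to Knaster and Reichbach \cite{KR}.

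\begin{lemma}\label{lem:KR}
Let $A$ and $A'$ be non-empty closed nowhere dense subsets of two compact metric spaces, and let $h:A\to A'$ be a homeomorphism. Given null partitions of the two complements, there is a bijection $C\mapsto C'$ between them such that $C_k\to a\in A$ implies $C_k'\to h(a)$. One pair $(C,C')$ may be prescribed.
\end{lemma}

\begin{proof}
Enumerate both partitions. By compactness, the distance from the $i$th member of the first to a nearest point $a_i\in A$ tends to zero. Every neighbourhood of a point of $A'$ contains infinitely many members of the second. So there is an injection sending the $i$th member of the first to a member of the second lying within $1/i$ of $h(a_i)$. Choose an injection in the other direction in the same way. The Schr\"oder--Bernstein argument gives a bijection each of whose pairs comes from one of these injections, and it has the required property. Changing finitely many pairs does no harm.
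\end{proof}

\subsection{Purely infinite relations}

The following is a version, for equivalence relations, of Matui's notion of a purely infinite minimal groupoid \cite{Matui}.

\begin{definition}
An ample relation $R$ is \emph{purely infinite} if, for every non-empty open set $U\subseteq X$, there is an inner homeomorphism of $X$ onto a clopen subset of $U$.
\end{definition}

Such a relation is minimal and has no invariant probability measure.

\begin{lemma}\label{lem:PI}
Let $R$ be purely infinite.
\begin{enumerate}
\item Any two non-empty clopen sets are related by an inner homeomorphism.
\item There is a continuous injection $\{0,1\}^\N\to X$ which takes $E_0$-equivalent points to $R$-equivalent points.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $U$ and $V$, choose equivalent points $x\in U$ and $y\in V$. Use an inner homeomorphism to map the complement in $U$ of a small clopen neighbourhood of $x$ onto a clopen subset of $V\setminus\{y\}$. Next map what remains of $V$, except a small clopen neighbourhood of $y$, onto a clopen subset of what remains of $U\setminus\{x\}$. Continuing gives a homeomorphism $U\setminus\{x\}\to V\setminus\{y\}$, which extends by $x\mapsto y$.

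(2) Inductively choose inner homeomorphisms $\psi^k_0,\psi^k_1$ of $X$ onto disjoint clopen sets, so small that each $\psi^1_{z_1}\cdots\psi^k_{z_k}(X)$ has diameter less than $1/k$. Send $z$ to the point common to these sets. If two sequences agree after the $k$th coordinate, their images are obtained from a single point by two such compositions.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $R$ be ample and minimal. Suppose that every non-empty open set contains a clopen set $V$ with an inner homeomorphism $s$ of $V$ onto a proper clopen subset of $V$. Then $R$ is purely infinite.
\end{lemma}

\begin{proof}
Put $D=V\setminus s(V)$. The sets $s^n(D)$ are pairwise disjoint. By minimality and compactness, $X$ is partitioned into finitely many clopen sets, each with an inner homeomorphism onto a clopen subset of $D$. Follow the $n$th of these maps by $s^n$.
\end{proof}

\section{Embeddings into $E_0$}\label{sec:E0}

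In this section we show that the relations of interest embed into $E_0$. The case of $R_\sigma$ is also needed in the proof of the main theorem.

\begin{lemma}\label{lem:embed}
Let $R$ be an equivalence relation on $X$ and $\G$ a Hausdorff \'etale groupoid over $X$. For $n\ge1$, let $k_n:X\to\G$ be continuous, with $s(k_n(x))=x$ and $r(k_n(x))\sim x$. Put $\kappa_n(x)=k_n(x)k_{n+1}(x)^{-1}$. Suppose that $x\sim y$ implies $\kappa_n(x)=\kappa_n(y)$ for all large $n$. Then $R$ embeds into $E_0$.
\end{lemma}

\begin{proof}
Let $k_0(x)$ be the unit at $x$. Inductively cover $\kappa_n(X)$ by a finite family $\mathcal B_n$ of disjoint compact open bisections. Take them so small that $r(B_m\cdots B_n)$ has diameter less than $1/(n+1)$ whenever $m\le n$ and $B_i\in\mathcal B_i$. Let $f_n(x)$ be the member of $\mathcal B_n$ containing $\kappa_n(x)$.

If $x\sim y$, then $f_n(x)=f_n(y)$ for large $n$. Conversely, suppose that $f_n(x)=f_n(y)=B_n$ for all $n\ge m$. Then $r(k_m(x))$ and $r(k_m(y))$ lie in every $r(B_m\cdots B_n)$, so they are equal. Hence $x\sim y$, and $x=y$ if $m=0$. Now encode each $\mathcal B_n$ by binary words of a fixed length.
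\end{proof}

\begin{lemma}\label{lem:markers}
Let $\varphi:X\to X$ be continuous. There are clopen sets $B_1,B_2,\dots$ such that
\begin{enumerate}
\item every forward orbit meets every $B_n$,
\item each non-periodic point lies in only finitely many $B_n$,
\item each periodic orbit $O$ has a point $o$ with $O\cap B_n=\{o\}$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $p\ge2$, partition the points of least period $p$ into countably many compact invariant sets which are relatively open in the fixed set of $\varphi^p$. Call these sets \emph{blocks}, regard the fixed set of $\varphi$ as one more block, and enumerate the blocks. At each stage finitely many blocks will be \emph{settled}. A settled block comes with a compact set $T$ meeting each of its orbits once, and a clopen set $V\supseteq T$. We also keep a clopen set $G$ such that
\begin{itemize}
\item[$(*)$] every forward orbit visits $G$ infinitely often, and every orbit in an unsettled block has at least two points in $G$.
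\end{itemize}
Initially $G=X$, and the fixed set is settled with $V=X$.

To settle a block $K$ of period $p\ge2$, choose disjoint relatively clopen sets $T,T'\subseteq K\cap G$, each meeting every orbit in $K$ once. Let $V\subseteq G$ be a small clopen neighbourhood of $T$. Each $x\in V$ then has an iterate $y$ such that $y$ and $\varphi^p(y)$ are close to $T'$, and so lie in $G\setminus V$. Since $K$ is open in the fixed set of $\varphi^p$, we may assume that $y\ne\varphi^p(y)$ unless $y\in K$. Thus $(*)$ survives when we replace $G$ by $G\setminus V$.

To construct $B_n$, first settle the first $n$ blocks. For each settled block take a clopen neighbourhood of $T$, contained in $V$ and within $1/n$ of $T$. Let $P$ be the union of these sets, and $L$ the compact set of points whose forward orbits avoid $P$. Return times to $G$ are bounded, so there is $N$ such that periodic orbits of period greater than $N$ have at least three points in $G$. For $p=2,\dots,N$ in turn, the points of least period $p$ in $L$ form a compact set, because $L$ has no points of smaller period. Settle the finitely many blocks that this set meets, add their sets $V$ to $P$, and update $L$. Afterwards, the first return map $\tau:G\to G$ has no points of period one or two in $G\cap L$.

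Call $S\subseteq G$ \emph{sparse} if $x\in S$ implies $\tau(x),\tau^2(x)\notin S$. The set $G\cap L$ is covered by finitely many sparse clopen subsets of $G$. If $S_1$ and $S_2$ are sparse and clopen, then so is
\[
\tau^{-2}(S_1)\cup\{x\in\tau^{-2}(S_2)\mid \tau^i(x)\notin S_1\text{ for }0\le i\le4\},
\]
and an orbit which visits $S_1\cup S_2$ infinitely often also visits this set infinitely often. By induction, some sparse clopen set $S$ is visited by every forward orbit in $L$. Put $B_n=P\cup S$, so that (1) holds, and replace $G$ by $G\setminus S$. Sparseness preserves $(*)$.

Apart from the initial set $V=X$, all the sets $V$ and $S$ chosen in the construction are pairwise disjoint. The part of $B_n$ coming from a given block shrinks to its set $T$. Hence a point in infinitely many $B_n$ lies in some $T$, and then it lies in $B_n$ for all large $n$. This gives (2) and (3).
\end{proof}

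\begin{proposition}\label{prop:DR}
Let $\varphi:X\to X$ be a local homeomorphism and $Y$ a closed set, possibly empty, containing no periodic point. Then $R_{\varphi,Y}$ embeds into $E_0$.
\end{proposition}

\begin{proof}
Enlarge the set $B_n$ of Lemma~\ref{lem:markers} by a clopen neighbourhood of $Y$ lying within $1/n$ of $Y$. Let $k_n(x)$ be the arrow of the Deaconu--Renault groupoid which follows the forward orbit of $x$ to its first point in $B_n$. If $x\notin Y$ is not periodic, then $x\notin B_n$ for large $n$, so $\kappa_n(x)=\kappa_n(\varphi(x))$ for large $n$. If $x$ is periodic, then for large $n$ both arrows are the unit at the point $o$. Lemma~\ref{lem:embed} applies.
\end{proof}

Now let a countable group $\Gamma$ act freely on $X$. A proper length function on $\Gamma$ gives a metric $\rho(x,gx)=|g|$ on each orbit. The \emph{$r$-components} of a set $V$ are the classes of the relation generated by the pairs in $V$ at distance at most $r$. The action has \emph{dynamic asymptotic dimension} at most $d$ if, for every $r$, there is a partition of $X$ into clopen sets $V_0,\dots,V_d$ whose $r$-components have uniformly bounded $\rho$-diameter \cite{GWY}. The next argument is that of \cite{CJMST}, included for completeness.

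\begin{proposition}\label{prop:dad}
The orbit relation of a free action on $X$ with finite dynamic asymptotic dimension embeds into $E_0$.
\end{proposition}

\begin{proof}
We construct clopen covers $U^n_0,\dots,U^n_d$ of $X$. Say that $U_i^n$ \emph{cuts} $(x,y)$ if $\rho(x,y)\le n$ and exactly one of $x,y$ lies in $U_i^n$. Let $F_i^n$ be the relation generated by the pairs cut by $U_i^1,\dots,U_i^n$. Assume that the classes of each $F_i^{n-1}$ have diameter at most $D$. Take $V_0,\dots,V_d$ for $r=4D+3n$, and let $U_i^n$ be the $F_i^{n-1}$-saturation of $V_i$, which is clopen. A class of $F_i^n$ which is not a class of $F_i^{n-1}$ lies within $2D+n$ of a single $r$-component of $V_i$. So does each $n$-component of $U_i^n$. The induction can therefore continue.

For each $i$, a given pair is cut by at most one $U_i^n$. Let $E_n$ be generated by the pairs at distance at most $n$ which are cut by none of $U^n_0,\dots,U^n_d$. Each pair in the orbit relation lies in $E_n$ for all large $n$. The classes of $E_n$ are uniformly bounded and are determined by clopen conditions, so $E_n$ has a clopen transversal. Let $k_n(x)$ be the arrow of the transformation groupoid from $x$ to the point of this transversal in its $E_n$-class. Since the action is free, Lemma~\ref{lem:embed} applies.
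\end{proof}

\section{Orbit-breaking sequences}\label{sec:OB}

In \cite{DPS}, a single local homeomorphism is broken along a single closed set. We need to allow both to change at each step.

\begin{definition}
A \emph{break} of $R$ consists of a non-empty closed nowhere dense set $A\subseteq X$ and a family of inner homeomorphisms defined on $X$, called \emph{branches}, whose ranges form a null partition of $X\setminus A$. The inverses of the branches form a local homeomorphism $\pi:X\setminus A\to X$.
\end{definition}

Let $(A_k,\pi_k)_{k\ge1}$ be a sequence of breaks. For $x\in X$, put $x_0=x$ and $x_k=\pi_k(x_{k-1})$ for as long as this is defined. The sequence of branches used is the \emph{address} of $x$. If $x_{k-1}\in A_k$ for some $k$, we say that $x$ is \emph{broken} and call $x_{k-1}$ its \emph{end}.

\begin{definition}\label{def:OBS}
A sequence of breaks, together with an unbroken point $\omega$, is an \emph{orbit-breaking sequence} if
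\begin{enumerate}
\item[(I)] distinct unbroken points have distinct addresses,
\item[(II)] whenever $x\sim y$ are both unbroken, $x_k=y_k$ for some $k$,
\item[(III)] an unbroken point which is equivalent to a broken point is equivalent to $\omega$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:iso}
Let $((A_k,\pi_k),\omega)$ and $((A_k',\pi_k'),\omega')$ be orbit-breaking sequences for $R$ and $R'$. Suppose that there are homeomorphisms $h_k:A_k\to A_k'$ such that, for all $a\in A_k$ and $b\in A_l$,
\[
a\sim b\iff h_k(a)\sim h_l(b),\qquad a\sim\omega\iff h_k(a)\sim\omega'.
\]
Then $R$ and $R'$ are orbit equivalent.
\end{theorem}

\begin{proof}
For each $k$, match the branches of the two $k$th breaks by applying Lemma~\ref{lem:KR} to $h_k$. Do this so that the address of $\omega$ is matched with that of $\omega'$. By compactness and (I), each infinite sequence of branches is the address of exactly one point. A broken point is determined by its address and its end, and these can be prescribed freely. So we obtain a bijection $h$ by matching addresses and applying the maps $h_k$ to ends.

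The points whose addresses have a given initial segment form a clopen set, and $h$ matches these sets. They shrink to each unbroken point, so $h$ is continuous at unbroken points. Now let $x=\psi(a)$, where $a\in A_k$ and $\psi$ is a composition of $k-1$ branches, and let $\psi'$ be the matching composition. The map $(\psi')^{-1}h\psi$ equals $h_k$ on $A_k$, and it takes the range of each branch of the $k$th break onto the range of its partner. By the choice of the matching, it is continuous at $a$. Thus $h$ is a homeomorphism.

By (I) and (II), two unbroken points are equivalent exactly when their addresses eventually agree. Two broken points are equivalent exactly when their ends are. By (III), an unbroken point and a broken point are equivalent exactly when both are equivalent to $\omega$. Since $h(\omega)=\omega'$, both $h$ and $h^{-1}$ preserve all three conditions.
\end{proof}

\section{Constructing a shift}\label{sec:shift}

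Throughout this section, $R$ is purely infinite. Write it as the union of the graphs of homeomorphisms $\gamma_1,\gamma_2,\dots$ between clopen sets.

Suppose that $(s_a)$ is a family of homeomorphisms of $X$ onto disjoint clopen sets. For a word $p=a_1\cdots a_n$, write $s_p=s_{a_1}\cdots s_{a_n}$. The \emph{itinerary} of $x$ is the finite or infinite word whose finite prefixes are the words $p$ with $x\in s_p(X)$. Our goal is the following.

\begin{theorem}\label{thm:shift}
There are a countable set $W$, an unbounded function $\ell:W\to\N$, and inner homeomorphisms $t_w$, $w\in W$, of $X$ onto disjoint clopen sets, such that
\begin{enumerate}
\item the set $X\setminus\bigcup_wt_w(X)$ is non-empty and nowhere dense,
\item the sets $t_p(X)$, with $p$ a word in $W$, form a null family,
\item if $\ell$ is unbounded on the itinerary of $x$, and $y\sim x$, then the itineraries of $x$ and $y$ have a common tail.
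\end{enumerate}
\end{theorem}

\subsection{Adding letters}

Let $I$ be a countably infinite alphabet. By Proposition~\ref{prop:DR} and Lemma~\ref{lem:PI}(2), there is a continuous injection $\{0,1\}^\N\to X$ taking $R_\sigma$ into $R$. Precompose it with the substitution that replaces the $i$th letter of $I$ by $1^i0$. We obtain $\varepsilon:I^\N\to X$ with $\varepsilon(a\lambda)\sim\varepsilon(\lambda)$ for $a\in I$. For finite $J\subseteq I$, the restriction of $\varepsilon$ to $J^\N$ is a continuous injection with nowhere dense range.

Call a finite family $(s_a)_{a\in J}$ of inner homeomorphisms of $X$ onto disjoint clopen sets \emph{admissible} if
\begin{itemize}
\item the set $D=X\setminus\bigcup_{a\in J}s_a(X)$ is non-empty,
\item the sets $s_p(X)$, with $p$ a word in $J$, form a null family,
\item the point $j(\lambda)$ with itinerary $\lambda\in J^\N$ is equivalent to $\varepsilon(\lambda)$.
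\end{itemize}
Then $X$ is the disjoint union of the nowhere dense set $j(J^\N)$ and the sets $s_p(D)$. The empty family is admissible.

\begin{lemma}\label{lem:add}
Let $(s_a)_{a\in J}$ be admissible, $U$ a non-empty clopen set, and $K\subseteq I\setminus J$ finite and non-empty. Let $\delta_b$, $b\in K$, be inner homeomorphisms of $U$ onto disjoint clopen subsets of $D$ which do not cover $D$. Then there is an inner homeomorphism $s:X\to U$ such that adding the maps $s_b=\delta_bs$ gives an admissible family.
\end{lemma}

\begin{proof}
Put $J'=J\cup K$ and $D'=D\setminus\bigcup_b\delta_b(U)$. Let $e:(J')^\N\to U$ be $\varepsilon$ followed by an inner homeomorphism of $X$ onto $U$. The finite and infinite words in $J'$ form a compact space in which the finite words are isolated. By Lemma~\ref{lem:KR}, the complement in $U$ of the range of $e$ has a null partition $(U_q)$, indexed by the finite words in $J'$, such that $q\to\lambda$ implies $U_q\to e(\lambda)$.

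Define a set $D_q$ for each finite word $q$ in $J'$, and extend $j$ to $(J')^\N$, by
\[
D_p=s_p(D'),\qquad D_{pbq}=s_p\delta_b(U_q),\qquad j(pb\lambda)=s_p\delta_b(e(\lambda)),
\]
where $p$ is a word in $J$ and $b\in K$. Then $j$ is injective, $j(\lambda)\sim\varepsilon(\lambda)$, and $X$ is the disjoint union of the range of $j$ and the non-empty clopen sets $D_q$. Since the sets $s_p(X)$ form a null family, $j$ is continuous, and $q\to\lambda$ implies $D_q\to j(\lambda)$.

Let $s$ send $j(\lambda)$ to $e(\lambda)$, and let it map each $D_q$ onto $U_q$ by an inner homeomorphism from Lemma~\ref{lem:PI}(1). The two convergence properties show that $s$ is a homeomorphism, and it is inner. For every $a\in J'$ we now have $s_a(D_q)=D_{aq}$ and $s_a(j(\lambda))=j(a\lambda)$. Thus $s_q(X)$ consists of the sets $D_{qq'}$ and the points $j(q\lambda)$. It therefore converges to $j(\lambda)$ whenever $q\to\lambda$. By compactness, the sets $s_q(X)$ form a null family.
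\end{proof}

Let $\Omega$ be the set of finite and infinite words in $I$. Give it the topology generated by the cylinders $[p]=\{px\mid x\in\Omega\}$ and their complements. It is a Cantor set, and the cylinders form a null family. Let $T$ be the relation on $\Omega$ generated by the pairs $(x,ax)$.

\begin{proposition}\label{prop:generic}
Let $b_1,b_2,\dots$ be distinct letters which omit infinitely many letters of $I$. For each $k$, let $\mathcal P_k$ be a finite set of words involving none of $b_k,b_{k+1},\dots$. Then $X$ can be identified with $\Omega$ in such a way that $T\subseteq R$, and $(x,\gamma_i(x))\in T$ whenever $i\le k$, $p\in\mathcal P_k$, and $x\in[pb_k]$ lies in the domain of $\gamma_i$.
\end{proposition}

\begin{proof}
Call the letters other than the $b_k$ \emph{ordinary}. Fix $y_0\in X$. We enlarge an admissible family by repeated use of Lemma~\ref{lem:add}, always keeping $y_0\in D$. At the $m$th use, we take the new ranges so small that their images under all the existing maps $s_p$ have diameter less than $1/m$. This is possible because the sets $s_p(X)$ form a null family.

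At stage $k$, first add any ordinary letters occurring in $\mathcal P_k$ which are not yet present. The union of the sets $s_q(D\setminus\{y_0\})$ is open and dense. On it, $\beta(s_q(z))=z$ defines an inner local homeomorphism. Outside a nowhere dense set, each $x\in D\setminus\{y_0\}$ has the following two properties. First, for $i\le k$ and $p\in\mathcal P_k$, the point $\gamma_is_p(x)$ lies in the domain of $\beta$ whenever it is defined. Second, among the identity and those maps $\beta\gamma_is_p$ which are defined at $x$, any two either differ at $x$ or agree near $x$.

On a small clopen neighbourhood $U$ of such a point, the distinct maps among these are inner homeomorphisms onto disjoint clopen subsets of $D\setminus\{y_0\}$. We may also assume that each $\gamma_is_p$ is either defined nowhere on $U$ or maps all of $U$ into one set $s_q(D)$. Apply Lemma~\ref{lem:add}, indexing the identity by $b_k$ and the other maps by unused ordinary letters. Then each $\gamma_is_ps_{b_k}$ is either nowhere defined or of the form $s_qs_a$. Finish the stage by adding ordinary letters, including the first unused one, until $D$ has diameter less than $1/k$.

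In the end, all letters are present and their ranges partition $X\setminus\{y_0\}$. The itinerary map $X\to\Omega$ is continuous and surjective, and a finite itinerary $p$ belongs only to $s_p(y_0)$. An infinite itinerary with finitely many distinct letters determines a point, by admissibility. So does any other infinite itinerary: its first letter added after the $m$th use of Lemma~\ref{lem:add} confines the point to a set of diameter less than $1/m$. Hence the itinerary map is a homeomorphism. It turns $s_a$ into $x\mapsto ax$, and the conclusions follow.
\end{proof}

\subsection{Recoding}

In Proposition~\ref{prop:generic}, the letter $b_k$ is useful only after finitely many prefixes. To remove this restriction, we group letters into words in which the letters $b_k$ pay for everything else.

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Take $I=\{1,2,\dots\}\times\Z$, and call the two coordinates of $a\in I$ its \emph{label} $\ell(a)$ and its \emph{value}. Let $b_1,b_2,\dots$ be the letters of positive value, and let $H_k$ be the sum of the values of $b_1,\dots,b_k$. Choose an injection $c:I\to\{1,2,\dots\}$ with $c(b_k)>H_k$.

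Let $x\in\Omega$ and $v\ge0$. A position in $x$ is a \emph{$v$-record} if its label exceeds $v$ and all earlier labels. Give each $v$-record the value of its letter as a weight. Give any other position, with letter $a$, the weight $-c(a)$. Let $S_v(x,j)$ be the sum of the first $j$ weights. A \emph{$v$-stop} is a $v$-record at which $S_v$ is positive and larger than at all earlier $v$-records. The letter at a stop has positive value. Directly from the definition, we have the following.
\begin{itemize}
\item[(a)] If $x=wz$ and $w$ ends at a $0$-stop with label $u$, then the later $0$-stops of $x$ are the $u$-stops of $z$.
\end{itemize}
Along a common tail with unbounded labels, two words eventually have the same $0$-records, and their sums $S_0$ eventually differ by a constant. This gives the next fact.
\begin{itemize}
\item[(b)] If $x$ has infinitely many $0$-stops and $(x,y)\in T$, then $x$ and $y$ have the same $0$-stops far enough along a common tail.
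\end{itemize}

Let $\mathcal P_k$ be the set of words whose labels are less than $\ell(b_k)$, which involve none of $b_k,b_{k+1},\dots$, and whose negative weights, for $v=0$, sum to at least $-H_k$. This set is finite. Identify $X$ with $\Omega$ by Proposition~\ref{prop:generic}. We claim:
\begin{itemize}
\item[(c)] If $x$ has infinitely many $0$-stops, then its $R$-class is its $T$-class.
\end{itemize}
Given a $0$-stop $j$, let $k$ be largest such that $b_k$ occurs at a $0$-record no later than $j$. Records have distinct letters, so the positive weights up to $j$ sum to at most $H_k$. Hence the negative ones sum to more than $-H_k$. In particular, no $b_i$ with $i\ge k$ occurs at a non-record position before $j$. Thus $x\in[pb_k]$ for some $p\in\mathcal P_k$. As $j\to\infty$ we have $k\to\infty$. So $(x,\gamma_i(x))\in T$ whenever $\gamma_i(x)$ is defined, which proves (c).

Next we define $\theta_v:\Omega\to\Omega$. If all labels of $x$ are at most $v$, put $\theta_v(x)=x$. Otherwise let $j$ be the first position with label greater than $v$. Let $M$ be the maximum of $0$ and the sums $S_0(x,i)$ at $0$-records $i<j$. Obtain $\theta_v(x)$ by adding
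\[
M-S_0(x,j-1)+S_v(x,j-1)
\]
to the value of the $j$th letter. This integer depends only on the preceding letters, so $\theta_v$ permutes the cylinders of each length. It is therefore a homeomorphism, and it is inner. For $i\ge j$ we have $S_0(\theta_v(x),i)=S_v(x,i)+M$. Consequently:
\begin{itemize}
\item[(d)] The $0$-stops of $\theta_v(x)$ with label greater than $v$ are the $v$-stops of $x$. They have the same labels, and are followed by the same words.
\end{itemize}

Let $W$ be the set of finite words whose only $0$-stop is the last position, and let $\ell(w)$ be the label there. Define
\[
t_w(z)=w\,\theta_{\ell(w)}^{-1}(z).
\]
These are inner homeomorphisms onto the disjoint cylinders $[w]$. Any finite word acquires a $0$-stop when we append a letter of large label and large value. Hence $\ell$ is unbounded, and (1) holds since the empty word has no stop. Distinct compositions of the $t_w$ have distinct cylinders as their ranges, which gives (2).

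For (3), suppose that $x$ has a $0$-stop with label greater than $v$. Let $u$ be the label of the first such stop and $z$ the word following it, and put $\rho_v(x)=\theta_u(z)$. Now let $x=t_w(x')$. If $\ell(w)>v$, then $\rho_v(x)=x'$. If $\ell(w)\le v$, then (a) and (d) show that $\rho_v(x)$ is defined exactly when $\rho_v(x')$ is. In that case they are equal, and the relevant stop occurs earlier in $x'$. By induction, $\rho_v(x)$ is defined exactly when the $W$-itinerary of $x$ has a letter with $\ell>v$. Moreover, $x=t_p(\rho_v(x))$, where $p$ is the itinerary up to and including the first such letter.

If $\ell$ is unbounded on the itinerary of $x$, then $x$ has infinitely many $0$-stops. For $y\sim x$, (c) and (b) give $\rho_v(x)=\rho_v(y)$ for large $v$. This proves (3).
\end{proof}

\section{Orbit-breaking along embedded relations}\label{sec:main}

Let $R$ be purely infinite, and fix maps $t_w$ as in Theorem~\ref{thm:shift}. From now on, letters and itineraries refer to $W$. Parts (1) and (2) of that theorem have the following consequence.
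\begin{itemize}
\item[$(\dagger)$] Every neighbourhood of a point $x$ contains a set $t_q(X)$. If the itinerary of $x$ is infinite, $q$ can be taken to be a prefix of it. Otherwise, $q$ can be taken to be the itinerary followed by one letter, chosen outside any given finite set.
\end{itemize}

From a sequence of distinct letters along which $\ell\to\infty$, choose distinct letters $d$, $c_n$ for $n\ge0$, and $e_{i,0},e_{i,1}$ for $i\ge0$. Put $\mu_n=c_0c_1\cdots c_n$. The letter $c_0$ occurs only at the start of $\mu_n$, so two occurrences of these words cannot overlap unless they start together.

For $n\ge1$, let $Z_n$ be the set of points whose itinerary, with $\mu_{n-1}$ placed in front, does not contain $\mu_n$. Its complement is the disjoint union of the sets $t_p(X)$ for which the first occurrence of $\mu_n$ in $\mu_{n-1}p$ is at the end. The set $Z_n$ is closed and non-empty, and it is nowhere dense by $(\dagger)$. So these maps $t_p$ are the branches of a break $(Z_n,\pi_n)$. Let $\omega$ be the point with itinerary $c_1c_2c_3\cdots$.

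\begin{proposition}\label{prop:standard}
The breaks $(Z_n,\pi_n)$ and the point $\omega$ form an orbit-breaking sequence.
\end{proposition}

\begin{proof}
Write $\hat x$ for the itinerary of $x$ with $c_0$ placed in front. By induction, $x_n$ is defined exactly when $\mu_n$ occurs in $\hat x$, and its itinerary is what follows the first occurrence. In particular, $\omega$ is unbroken. Condition (I) follows from Theorem~\ref{thm:shift}(2).

Let $x$ be unbroken and $y\sim x$. Since $\hat x$ contains every $c_n$, Theorem~\ref{thm:shift}(3) shows that $\hat x$ and $\hat y$ have a common tail. The starting position of the first $\mu_n$ in $\hat x$ is non-decreasing in $n$. If it is bounded, then $\hat x$ ends in $\hat\omega$. So if $x\not\sim\omega$, these positions tend to infinity, and the same holds for $\hat y$. Then $y$ is unbroken and $x_n=y_n$ for large $n$.

It remains to check (II) when $x$ and $y$ are unbroken and equivalent to $\omega$. In this case $\hat x$ and $\hat y$ contain $c_0$ only finitely often. Hence both end in $\hat\omega$, and $x_n=y_n=\omega_n$ for large $n$.
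\end{proof}

Say that a closed set $A\subseteq Z_{n+1}$ is \emph{small} if no itinerary of a point of $A$ contains $\mu_nd$. The next two lemmas say that any closed restriction of $E_0$ can be embedded as a small set, and that orbits can be broken along small sets.

\begin{lemma}\label{lem:extend}
Let $n\ge0$, and let $C\subseteq\{0,1\}^\N$ be closed and non-empty, with the relation $E_0$. Let $f:C\to X$ be an embedding such that no itinerary of a point of $f(C)$ contains $\mu_n$. Then there is an embedding $g$ of $(\{0,1\}^\N,E_0)$ onto a small subset of $Z_{n+1}$ such that $g(z)\sim f(z)$ for all $z\in C$.
\end{lemma}

\begin{proof}
Take a null partition of the complement of $C$. For each member $V$, choose a nearest point $z_V\in C$. By $(\dagger)$, there is a word $q_V$ not containing $\mu_n$ such that $t_{q_V}(X)$ lies within $\operatorname{dist}(V,C)$ of $f(z_V)$. Put $q(z)=q_V$ for $z\in V$. Then $q$ is locally constant, and
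\begin{equation}\label{eq:conv}
t_{q(z)}(X)\to f(z')\quad\text{as }z\to z'\in C.
\end{equation}

List the finite binary words $p_0,p_1,\dots$ in order of length, starting with the empty word. For $z=z_0z_1\cdots$, let $z^{(i)}$ be the result of replacing the first $|p_i|$ coordinates by $p_i$. If $z^{(i)}\notin C$, put
\[
u_i(z)=q(z^{(i)})\,\mu_n\,e_{i,z_{|p_i|}}.
\]
If no $z^{(i)}$ lies in $C$, let $g(z)$ be the point with itinerary $d\,u_0(z)u_1(z)\cdots$. Otherwise let $i$ be least with $z^{(i)}\in C$, and put
\[
g(z)=t_{d\,u_0(z)\cdots u_{i-1}(z)}\bigl(f(z^{(i)})\bigr).
\]
Each $u_i$ is locally constant on its open domain. So $g$ is continuous at points of the first kind by Theorem~\ref{thm:shift}(2). It is continuous at points of the second kind by \eqref{eq:conv} and the continuity of $f$.

The only occurrences of $\mu_n$ in the itinerary of $g(z)$ are the displayed ones, and each is followed by one of the letters $e_{i,0},e_{i,1}$. Since the itinerary begins with $d$, the range of $g$ is a small subset of $Z_{n+1}$. It also follows that the words $u_i(z)$ which are used can be read off from $g(z)$. In the first case they give every coordinate of $z$. In the second they give the first $|p_i|$ coordinates, and $f(z^{(i)})$ gives the rest. So $g$ is injective.

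The points of the second kind are those equivalent to some $z'\in C$, and for these $g(z)\sim f(z')$. Thus $g$ preserves and reflects equivalence among them. Now let $z$ be of the first kind. Then $\ell$ is unbounded on the itinerary of $g(z)$, so Theorem~\ref{thm:shift}(3) applies. If $g(z')\sim g(z)$, then $z'$ is also of the first kind, and the letters following $\mu_n$ in the two itineraries eventually agree. Hence $z'\sim z$. Conversely, if $z'\sim z$, then $u_i(z')=u_i(z)$ for large $i$, and so $g(z')\sim g(z)$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $A$ be a non-empty small subset of $Z_{n+1}$. There is a break $(A,\pi)$ such that the compositions $\psi t_p$, with $\psi$ a branch of $\pi$ and $t_p$ a branch of $\pi_{n+1}$, are exactly the branches of $\pi_{n+1}$.
\end{lemma}

\begin{proof}
Call the ranges of the branches of $\pi_{n+1}$ \emph{cells}, and call a set \emph{saturated} if it contains each cell that it meets. Say that a map $\psi:X\to X$ is \emph{compatible} if $\psi(Z_{n+1})\subseteq Z_{n+1}$ and $\psi t_p$ is a branch of $\pi_{n+1}$ whenever $t_p$ is. It suffices to find a break along $A$ whose branches are compatible.

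If $\mu_nq$ does not contain $\mu_{n+1}$, then $t_{q\mu_nd\mu_n}$ is compatible, and its range is saturated and disjoint from $A$. By $(\dagger)$, each neighbourhood of a point of $A$ contains such a range. Inductively choose a sequence $\mathcal F$ of these maps whose ranges are disjoint, form a null family, and accumulate exactly on $A$.

The part of $X\setminus A$ outside these ranges is open and saturated. It has a null partition $(Q_k)$ into saturated sets. To see this, start from any null partition. Each member splits only finitely many cells, because it is clopen and the cells form a null family. Remove the split cells from the members and take them as members in their own right.

Let $a_k\in A$ be a point nearest to $Q_k$. Choose distinct maps $\chi_{k,i}\in\mathcal F$, for all $k$ and all $i\ge1$, whose ranges lie within $1/k$ of $a_k$ and converge to $a_k$ as $i\to\infty$. Let $\chi_{k,0}$ be the identity. For $i\ge0$, define
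\[
\psi_{k,i}=\chi_{k,i}\text{ on }Q_k,\qquad \psi_{k,i}=\chi_{k,i+1}\text{ on }X\setminus Q_k.
\]
These are inner homeomorphisms onto clopen sets, and they are compatible because $Q_k$ is saturated. For fixed $k$, their ranges partition $Q_k\cup\bigcup_{i\ge1}\chi_{k,i}(X)$ and converge to $a_k$. If there are infinitely many $Q_k$, the diameter of this union tends to zero with $k$. So the maps $\psi_{k,i}$, together with the unused members of $\mathcal F$, are the branches of the required break.
\end{proof}

Suppose that, for any collection of indices $n$, we insert such a break just before $(Z_{n+1},\pi_{n+1})$. Then $\pi_{n+1}\circ\pi=\pi_{n+1}$, with the same domain and the same branches. The unbroken points do not change, and the result is again an orbit-breaking sequence.

\begin{theorem}\label{thm:main}
An ample equivalence relation on the Cantor set is orbit equivalent to $R_\sigma$ if and only if it is purely infinite and embeds into $E_0$.
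\end{theorem}

\begin{proof}
The relation $R_\sigma$ is purely infinite, since prefixing a word is inner. It embeds into $E_0$ by Proposition~\ref{prop:DR}. Both properties are preserved by orbit equivalence. So it suffices to show that any two relations $R$ and $R'$ with these properties are orbit equivalent.

Take the orbit-breaking sequences of Proposition~\ref{prop:standard} for $R$ and $R'$, and interleave their sets:
\[
(L_1,L_2,L_3,L_4,\dots)=(Z_1',Z_1,Z_2',Z_2,\dots).
\]
Each $L_k$ may be regarded as a closed subset of $(\{0,1\}^\N,E_0)$. Let $\zeta\in Z_1'$ be the point with itinerary $c_2'c_3'\cdots$, so that $\zeta\sim\omega'$. Apply Lemma~\ref{lem:extend} with $n=0$, $C=\{\zeta\}$ and $f(\zeta)=\omega$. This gives an embedding $g_1:L_1\to L_2$ with small range and $g_1(\zeta)\sim\omega$.

Suppose that $g_k:L_k\to L_{k+1}$ has been chosen. The sets $L_k$ and $L_{k+2}$ are the $n$th and $(n+1)$st sets of the same system, for some $n$, and no itinerary in the $n$th set contains the $n$th marker word. Apply Lemma~\ref{lem:extend} to $C=g_k(L_k)$ and $f=g_k^{-1}$. We obtain an embedding $g_{k+1}:L_{k+1}\to L_{k+2}$ with small range such that
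\begin{equation}\label{eq:back}
g_{k+1}g_k(z)\sim z\qquad\text{for all }z\in L_k.
\end{equation}

Using Lemma~\ref{lem:split}, insert a break along $g_k(L_k)$ just before the break along $L_{k+1}$, for every $k$. The new orbit-breaking sequences have the sets
\[
\begin{array}{cccccl}
g_1(L_1),&L_2,&g_3(L_3),&L_4,&\dots&\text{for }R,\\
L_1,&g_2(L_2),&L_3,&g_4(L_4),&\dots&\text{for }R'.
\end{array}
\]
Match the two $k$th sets by $g_k$.

We check the hypothesis of Theorem~\ref{thm:iso}. For $z\in L_k$, the points $z$, $g_k(z)$, $g_{k+1}g_k(z),\dots$ lie alternately in the two systems. By \eqref{eq:back}, those in the same system are equivalent. So, given two matched pairs and a large $N$, we can replace each by a pair of the form $(z,g_N(z))$ without changing the classes involved. Since $g_N$ is an embedding, the two pairs are equivalent in one system exactly when they are equivalent in the other. Taking one pair to be $(\zeta,g_1(\zeta))$ gives the condition on $\omega$ and $\omega'$. Theorem~\ref{thm:iso} completes the proof.
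\end{proof}

\section{Local homeomorphisms and group actions}\label{sec:appl}

It remains to verify pure infiniteness for the systems of Section~\ref{sec:E0}.

\begin{theorem}\label{thm:local}
Let $\varphi$ be a surjective local homeomorphism of the Cantor set which is not injective. If $R_\varphi$ is minimal, then it is orbit equivalent to $R_\sigma$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:DR} and Theorem~\ref{thm:main}, it is enough to check the hypothesis of Lemma~\ref{lem:criterion} for an arbitrary non-empty clopen set $V$. Finitely many sets $\varphi^{-k}(\varphi^l(V))$ cover $X$. Applying a high power of $\varphi$ gives $X=\bigcup_{l\ge1}\varphi^l(V)$. Thus every finite backward path extends to an infinite one which visits $V$ infinitely often. In particular, the first return map $\tau$ is a local homeomorphism from an open subset of $V$ onto $V$.

Let $C$ be the set of points with exactly one preimage under every $\varphi^n$. It is closed, and $\varphi^{-1}(C)\subseteq C$. If $C$ were non-empty, then $\bigcap_n\varphi^{-n}(C)$ would be a non-empty closed union of classes. It would equal $X$, making $\varphi$ injective. So $C$ is empty, and each point of $V$ has two distinct backward paths visiting $V$ infinitely often. Hence $\tau$ is not injective. Since $V$ is compact and totally disconnected, $\tau$ has a continuous section. This is an inner homeomorphism of $V$ onto a proper clopen subset.
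\end{proof}

\begin{corollary}
Let $\varphi$ and $\psi$ be surjective local homeomorphisms of the Cantor set such that $R_\varphi$ and $R_\psi$ are minimal. Then $R_\varphi$ and $R_\psi$ are orbit equivalent if and only if some homeomorphism carries the set of $R_\varphi$-invariant probability measures onto the set of $R_\psi$-invariant probability measures.
\end{corollary}

\begin{proof}
The condition is necessary. The set of invariant measures is non-empty for a homeomorphism, and is empty otherwise by Theorem~\ref{thm:local}. So if the condition holds, either both maps are invertible or neither is. The first case is \cite[Theorem 2.2]{GPS}, and the second is Theorem~\ref{thm:local}.
\end{proof}

\begin{theorem}\label{thm:actions}
Let a countable group $\Gamma$ act freely and minimally on the Cantor set, with finite dynamic asymptotic dimension and no invariant probability measure. Then its orbit relation is orbit equivalent to $R_\sigma$.
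\end{theorem}

\begin{proof}
By Proposition~\ref{prop:dad}, we need only prove pure infiniteness. Let $d$ be the dimension. Given a non-empty open set $U$, choose disjoint non-empty clopen sets $U_0,\dots,U_d\subseteq U$. By minimality, there is a finite set $F_1\subseteq\Gamma$ with $F_1^{-1}U_i=X$ for each $i$. Hence $|F_1S\cap U_i|\ge|S|/|F_1|$ for every finite $S\subseteq X$.

There are also a finite set $F_2\subseteq\Gamma$ and $\lambda>1$ with $|F_2S|\ge\lambda|S|$ for every finite $S$. Otherwise, normalized counting measures on almost invariant finite sets would accumulate at an invariant measure. So, for $F=F_1F_2^k$ with $k$ large, we have $|FS\cap U_i|\ge|S|$ for all $S$ and $i$.

Take $V_0,\dots,V_d$ as in the definition of the dimension, with $r$ at least the length of each element of $F^{-1}F$. By Hall's theorem, each $r$-component of $V_i$ can be injected into $U_i$ by moving its points by elements of $F$. Different components of $V_i$ have disjoint images. The components make up finitely many clopen towers, which we may refine so that the same elements of $F$ work throughout each tower. Together these maps give an inner homeomorphism of $X$ onto a clopen subset of $U$.
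\end{proof}

\begin{example}
Theorem~\ref{thm:local} applies to every infinite irreducible one-sided shift of finite type. In particular, it applies to the shift on infinite reduced words in the free group $\mathbb F_n$, $2\le n<\infty$, whose orbits are those of the boundary action. So all of these systems are orbit equivalent.
\end{example}

\begin{example}
Let $S$ be any minimal ample relation which embeds into $E_0$, such as the orbit relation of a minimal homeomorphism of the Cantor set. Then $R_\sigma\times S$ embeds into $E_0\times E_0\cong E_0$, and it is purely infinite by Lemma~\ref{lem:criterion}. Hence $R_\sigma\times S$ is orbit equivalent to $R_\sigma$. Thus the class of $R_\sigma$ is closed under finite products. For instance, the action of $\mathbb F_2\times\mathbb F_2$ on $\partial\mathbb F_2\times\partial\mathbb F_2$ is orbit equivalent to that of $\mathbb F_2$ on $\partial\mathbb F_2$.
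\end{example}

\begin{example}
Every countably infinite group of finite asymptotic dimension has a free minimal Cantor action of finite dynamic asymptotic dimension \cite[Section 6]{GWY}. Such an action is amenable, so it has no invariant probability measure if the group is not amenable. By Theorem~\ref{thm:actions}, any two countable non-amenable groups of finite asymptotic dimension have free minimal actions on the Cantor set with the same orbits.
\end{example}

\begin{example}
Let $(X,\varphi)$ and $Y$ satisfy the hypotheses of \cite[Proposition 3.3]{DPS}, with $X$ a Cantor set. The proof of that result shows that the orbit-breaking groupoid is minimal and locally contracting. So every non-empty open set contains an open set $O$ with an inner homeomorphism $s$, defined on a neighbourhood of $\overline O$ and with open range, such that $s(\overline O)\subsetneq O$. Any clopen set $V$ with $s(\overline O)\subsetneq V\subseteq O$ is as in Lemma~\ref{lem:criterion}. By Proposition~\ref{prop:DR} and Theorem~\ref{thm:main}, $R_{\varphi,Y}$ is orbit equivalent to $R_\varphi$. Thus breaking orbits along $Y$ can change the $K$-theory, but it does not change the orbit equivalence class.
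\end{example}

\begin{remark}
Neither hypothesis of Theorem~\ref{thm:main} can be omitted. The relation $E_0$ is minimal and has an invariant measure. If $S$ comes from a free minimal Cantor action of $\mathbb F_2$ with an invariant probability measure, then $R_\sigma\times S$ is purely infinite and is not Borel hyperfinite. We do not know whether every minimal topologically amenable Cantor action without an invariant probability measure satisfies the two hypotheses.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BJ} C. M. Boykin and S. Jackson, \emph{Borel boundedness and the lattice rounding property}, in: Advances in Logic, Contemp. Math. 425, Amer. Math. Soc., 2007, 113--126.

\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023), 3175--3226.

\bibitem{DPS} R. J. Deeley, I. F. Putnam and K. R. Strung, \emph{Orbit-breaking in Deaconu--Renault groupoids and models for UCT Kirchberg algebras}, arXiv:2609.31883.

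\bibitem{DJK} R. Dougherty, S. Jackson and A. S. Kechris, \emph{The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994), 193--225.

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, \emph{Extensions with an AF ideal and a real-rank-zero A$\mathbb T$ quotient. II. Dynamical realization and orbit equivalence}, arXiv:2612.40196.

\bibitem{GJ} S. Gao and S. Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. 201 (2015), 309--383.

\bibitem{GMPS} T. Giordano, H. Matui, I. F. Putnam and C. F. Skau, \emph{Orbit equivalence for Cantor minimal $\Z^d$-systems}, Invent. Math. 179 (2010), 119--158.

\bibitem{GPS} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Topological orbit equivalence and $C^*$-crossed products}, J. Reine Angew. Math. 469 (1995), 51--111.

\bibitem{GPS2} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Affable equivalence relations and orbit structure of Cantor dynamical systems}, Ergodic Theory Dynam. Systems 24 (2004), 441--475.

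\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras}, Math. Ann. 367 (2017), 785--829.

\bibitem{KR} B. Knaster and M. Reichbach, \emph{Notion d'homog\'en\'eit\'e et prolongements des hom\'eomorphies}, Fund. Math. 40 (1953), 180--193.

\bibitem{Mat} K. Matsumoto, \emph{Orbit equivalence of topological Markov shifts and Cuntz--Krieger algebras}, Pacific J. Math. 246 (2010), 199--225.

\bibitem{MM} K. Matsumoto and H. Matui, \emph{Continuous orbit equivalence of topological Markov shifts and Cuntz--Krieger algebras}, Kyoto J. Math. 54 (2014), 863--877.

\bibitem{Matui} H. Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. 705 (2015), 35--84.

\bibitem{Put} I. F. Putnam, \emph{The $C^*$-algebras associated with minimal homeomorphisms of the Cantor set}, Pacific J. Math. 136 (1989), 329--353.

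\bibitem{SWW} D. Sullivan, B. Weiss and J. D. M. Wright, \emph{Generic dynamics and monotone complete $C^*$-algebras}, Trans. Amer. Math. Soc. 295 (1986), 795--809.

\end{thebibliography}

\end{document}
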